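\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcounter{paraga}[section]
\newcommand{\paraga}{\medskip\stepcounter{paraga}\noindent{\bf\arabic{paraga}.}\ }
\def\R{\mathbb R}
\def\T{\mathbb T}
\def\Z{\mathbb Z}
\def\eps{\varepsilon}
\def\cL{\mathcal L}
\DeclareMathOperator{\osc}{osc}

\title{\textbf{Exponential stability for near-integrable non-convex Hamiltonians and a conjecture of Nekhoroshev}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove Nekhoroshev's conjecture that quasi-convex Hamiltonians are the most stable of all steep Hamiltonians. With $n$ degrees of freedom, the stability exponent never exceeds the quasi-convex value $1/(2(n-2))$, and it is at most $1/(3(n-3))$ as soon as the torsion is indefinite at one point. When there is a single non-convex direction, we show that the exponent is at least $1/(qn)$, where $q-1$ bounds the steepness indices, and that the factor $q$ is optimal.
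\end{abstract}

\section{Introduction}

Consider an analytic Hamiltonian on $\T^n\times\R^n$ of the form
\[
H(\theta,I)=h(I)+f(\theta,I),\qquad |f|\le\eps\ll1 .
\]
When $h$ is \emph{steep}, a generic condition, Nekhoroshev's theorem \cite{Nek77} provides exponents $a,b>0$ such that every solution satisfies
\[
|I(t)-I_0|\le c_1\eps^b,\qquad |t|\le c_2\exp(c_3\eps^{-a}).
\]
The best value of $a$ for a given $h$ fixes the time scale on which Arnold diffusion \cite{Arn64} can first be seen. The question addressed here is how this value depends on the geometry of $h$.

For quasi-convex $h$ the answer is known. Lochak, Neishtadt and P\"oschel (\cite{Loc92}, \cite{LN92}, \cite{Pos93}) obtained $a=1/(2n)$. Bounemoura and Marco \cite{BM11} raised this to any $a<1/(2(n-1))$, and Zhang and Zhang \cite{ZZ17} to any $a<1/(2(n-2))$. The examples of Bessi (\cite{Bes96}, \cite{Bes97}) and Zhang \cite{Zha11}, built on particular quadratic Hamiltonians, show that one cannot go further. For Gevrey systems see \cite{MS02} and \cite{BM11}.

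Much less is known without convexity. The best published estimate, due to Guzzo, Chierchia and Benettin \cite{GCB16}, is
\[
a=(2np_1\cdots p_{n-2})^{-1},
\]
where the $p_j$ are the steepness indices. The simplest non-convex class consists of the \emph{three-jet non-degenerate} Hamiltonians, which occur in celestial mechanics \cite{BFG98}. Their indices are at most $2$ \cite{CFG19}, so the formula guarantees $a=1/(2^{n-1}n)$.

These are lower bounds, and they leave open whether a loss of convexity really shortens the stability time. Nekhoroshev conjectured in \cite{Nek77} that, for a given $n$, the convex systems are the most stable steep systems. This was tested numerically by Guzzo, Lega and Froeschl\'e \cite{GLF11}.

We prove the conjecture in terms of the exponent $a$. We show that \emph{every} steep $h$ satisfies
\[
a\le \frac1{2(n-2)},\qquad\text{and}\qquad a\le\frac1{3(n-3)}\quad\text{if its torsion is somewhere indefinite.}
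\]
The factor $3$ is the correct one, since we also prove stability with $a=1/(3n)$ in the three-jet class. More generally, with one non-convex direction, the product of the steepness indices can be replaced by their maximum.

The reason is geometric. If an energy level has a tangent line with contact of order $q$, the resonance in that direction has width $\eps^{1/q}$ instead of $\sqrt\eps$. Motion along its separatrix sweeps the other frequencies over an interval of this length, and the resonances that are crossed drive the diffusion. A non-convex steep energy level always has contacts of order $3$.

This sweeping is akin to the modulational diffusion of \cite{CLSV85}. From \cite{Arn64} we borrow the use of two small parameters and of a perturbation vanishing on an invariant cylinder. We freeze frequencies at badly approximable values, as in \cite{Bes97} and \cite{Zha11}, and we select the perturbation by a codimension count in the spirit of \cite{CY04}. The stability proof uses P\"oschel's normal form and his weighting of resonances by lattice volumes \cite{Pos93}.

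\section{Main results}

\paraga Let $\T=\R/2\pi\Z$, let $B\subset\R^n$ be an open ball, and fix $s>0$. We write $|f|_s$ for the supremum of $|f|$ on the complex $s$-neighbourhood of $\T^n\times B$. The function $h$ is real-analytic on this neighbourhood, and $\omega=\nabla h$ does not vanish on $\overline B$. The \emph{torsion} at $I$ is the restriction of the quadratic form $h''(I)$ to $\omega(I)^\perp$. We call $h$ quasi-convex if its torsion is definite on $\overline B$.

Let $\pi_M$ denote the orthogonal projection onto a subspace $M$. Recall that $h$ is steep with indices $p_1,\dots,p_{n-1}$ if, for some $c>0$,
\[
\max_{0\le \zeta\le\xi}\ \min_{v\in M,\,|v|=\zeta}|\pi_M\omega(I+v)|\ge c\,\xi^{p_j}
\]
whenever $I\in\overline B$, $0<\xi\le c$, and $M\subset\omega(I)^\perp$ has dimension $j$. In particular, no energy level of a steep Hamiltonian contains a segment.

The \emph{stability exponent} $a(h)$ is the supremum of the numbers $a$ with the following property. For each $\rho>0$ and all small $\eps$, if $|f|_s\le\eps$, then every solution of $h+f$ with $I_0\in B$ satisfies $|I(t)-I_0|\le\rho$ for $|t|\le\exp(\eps^{-a})$. By \cite{ZZ17}, a quasi-convex $h$ has $a(h)\ge1/(2(n-2))$.

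\paraga Our first result is the following.

\begin{theorem}\label{main}
Let $n\ge3$ and let $h$ be steep. Then
\[
a(h)\le\frac1{2(n-2)} .
\]
If $n\ge4$ and the torsion is indefinite at some point of $B$, then
\[
a(h)\le\frac1{3(n-3)} .
\]
\end{theorem}

So quasi-convex Hamiltonians maximize $a(h)$. For $n\ge6$, each of them is strictly more stable than each steep Hamiltonian with a point of indefinite torsion. We do not decide whether this is so for $n=4,5$. For semi-definite but degenerate torsion we claim only the first inequality.

The theorem follows from a more precise one. A pair $(I,v)\in B\times\R^n$ is a \emph{contact of order $q\ge2$} if
\[
h^{(j)}(I)v^j=0\quad(1\le j<q),\qquad h^{(q)}(I)v^q\ne0 .
\]
It is \emph{regular} if the torsion at $I$ is non-degenerate and the $q$ functions $I\mapsto h^{(j)}(I)v^j$, $0\le j<q$, have independent differentials at $I$.

\begin{theorem}\label{instab}
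Suppose that $h$ has a regular contact of order $q\le n-1$. There are $\rho,C>0$ such that, for every small $\eps$, one can find a trigonometric polynomial $f(\theta)$ with $|f|_s\le\eps$ and a solution of $h+f$, contained in $\T^n\times B$, with
\[
|I(T)-I_0|\ge\rho\qquad\text{for some}\quad 0<T\le\exp\Big(C\eps^{-\frac1{q(n-q)}}\Big).
\]
\end{theorem}

Regular contacts persist under $C^q$-small changes of $h$. For $3\le q\le n-1$, the function
\[
I_n+I_1^q+\sum_{j=1}^{q-1}I_1^jI_{j+1}+\frac12\sum_{j=3}^{n-1}I_j^2
\]
has one of order $q$ at the origin, with $v=e_1$. Taking $q=\lfloor n/2\rfloor$ gives the following.

\begin{corollary}
For $n\ge6$ there is a non-empty open set of Hamiltonians $h$ with $a(h)\le1/\lfloor n^2/4\rfloor$.
\end{corollary}

Steepness is generic (\cite{Nek73}, \cite{Bar25}), but no exponent of order $1/n$ can therefore hold for generic $h$.

\paraga We turn to lower bounds. Assume that at each point of $\overline B$ the torsion has at least $n-2$ non-zero eigenvalues of the same sign. Near a critical point, the restriction of $h$ to an affine subspace can then be written $\pm|y|^2+\varphi(u)$ in suitable coordinates, with $u\in\R$. We say that $h$ satisfies $(S_q)$ if, in addition, one of $\varphi''(0),\dots,\varphi^{(q)}(0)$ is always non-zero.

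\begin{theorem}\label{stab}
If $h$ satisfies $(S_q)$, there are $c,C,\eps_0>0$ such that, for $|f|_s\le\eps\le\eps_0$ and $I_0\in B$,
\[
|I(t)-I_0|\le C\eps^{\frac1{qn}},\qquad |t|\le\exp\big(c\,\eps^{-\frac1{qn}}\big).
\]
For all $q\ge3$ and $n\ge4$, there is a polynomial $h$ satisfying $(S_q)$ on a ball and such that $a(h)\le1/(q(n-2))$.
\end{theorem}

Condition $(S_2)$ is quasi-convexity, and we recover the exponents $a=b=1/(2n)$. A steep $h$ with the above signature and with indices at most $q-1$ satisfies $(S_q)$. Indeed, if the derivatives of $\varphi$ vanished up to order $q$, then $|\pi_M\omega|$ would be $O(|u|^q)$ along the curve $y=0$. For $n\le4$ this covers all steep Hamiltonians with non-degenerate torsion.

The three-jet condition requires that $h'v=h''v^2=h'''v^3=0$ only for $v=0$. It implies $(S_3)$. To see this, note that the torsion cannot vanish identically on a $2$-plane, since the odd function $h'''v^3$ has a zero on every circle. This gives the signature condition (compare \cite{CFG19}). Moreover, if $\varphi''(0)=0$, then $\varphi'''(0)=h'''v^3$ for a null vector $v$ of the torsion.

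\begin{corollary}
Let $n\ge4$. Every three-jet non-degenerate $h$ whose torsion is somewhere indefinite satisfies
\[
\frac1{3n}\le a(h)\le\frac1{3(n-3)} .
\]
\end{corollary}

The remaining gap, between $n$ and $n-3$, is left open.

\paraga The upper bounds extend to Gevrey classes. For $\alpha\ge1$ and $L>0$, define $a_\alpha(h)$ as above, using the norm
\[
|f|_{\alpha,L}=\sum_{l}L^{\alpha|l|}\,(l!)^{-\alpha}\sup|\partial^lf| .
\]

\begin{theorem}\label{gevrey}
Let $n\ge3$ and let $h$ be smooth and steep. Then $a_\alpha(h)\le1/(2\alpha(n-2))$. If $n\ge4$ and the torsion is somewhere indefinite, then $a_\alpha(h)\le1/(3\alpha(n-3))$.
\end{theorem}

For $n\ge8$ the last number is smaller than the exponent $1/(2\alpha(n-1))$ obtained in \cite{BM11} for quasi-convex Gevrey Hamiltonians.

\paraga In what follows, constants may depend on $h,B,s$ but not on the small parameters. We write $X\lesssim Y$ for $X\le CY$, and $X\asymp Y$ when also $Y\lesssim X$. Norms of vectors are Euclidean unless otherwise indicated.

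\section{Instability in the analytic case}

The construction has three parts. We find a resonant curve along which a pendulum of size $\eta$ has width $\eta^{1/q}$. We show that its separatrix crosses enough resonances of moderate order to produce a non-degenerate Melnikov function. We then obtain a drifting orbit from Brouwer's theorem. Only the smoothness of $h$ is used.

\paraga We begin with the existence of contacts.

\begin{lemma}\label{contact}
If no energy level contains a segment, then $h$ has a regular contact of order $2$. If moreover the torsion is indefinite at a point of $B$, then $h$ has a regular contact of order $3$.
\end{lemma}

\begin{proof}
Every open piece of an energy level contains a point of non-degenerate torsion. Otherwise some piece is the graph of a function $g$ whose Hessian has constant, non-maximal rank. The tangent space to a fibre of $\nabla g$ is the orthogonal complement of the tangent space to the image of $\nabla g$, so it is constant along the fibre. The fibres are thus affine, $g$ is affine on them, and the level contains a segment.

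At a non-degenerate point, choose $v\perp\omega$ with $h''v^2\ne0$. This is a contact of order $2$. It is regular because $\omega$ vanishes on $v$ and $h''v$ does not.

Now take a non-degenerate point with indefinite torsion, of energy $E$. Near it, the equations
\[
h(I)=E,\qquad h'(I)v=0,\qquad h''(I)v^2=0,\qquad v\neq0,
\]
define a non-empty manifold of pairs $(I,v)$. If $h'''(I)v^3$ vanished on it, the vector field $(v,0)$ would be tangent to it, and the level would contain a segment. So there is a contact of order $3$. The covectors $\omega$ and $h''v$ are independent by non-degeneracy. Both vanish on $v$, while $h'''v^2$ does not, so the contact is regular.
\end{proof}

\paraga Put $N=n-1$. Write $(x,y)\in\R\times\R^N$ for the actions and $(\phi,\theta)\in\T\times\T^N$ for the angles, and set
\[
\Omega=\partial_yh,\qquad w=\partial_x\partial_yh .
\]
Let $U\subset B$ be a small closed ball on which the torsion is non-degenerate, $\Omega_N\ne0$, and $\Omega,w$ are linearly independent. Fix $q\ge 2$ and an energy $E$. Fix also $\ell\ge0$ and a badly approximable $\beta\in\R^\ell$, so that $\operatorname{dist}(m\beta,\Z^\ell)\gtrsim|m|^{-1/\ell}$ for integers $m\ne0$. No condition is imposed if $\ell=0$.

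Assume that for each small $\eta>0$ there is a curve $I(\sigma)$, $0\le\sigma\le1$, in a fixed compact subset of the interior of $U$. Its speed is $\lesssim1$, its endpoints are at distance $\gtrsim1$, and each of its points $(x,y)$ satisfies:

\begin{itemize}
\item[(R1)] $h=E$, $\partial_xh=0$, $\tau:=\partial_x^2h>0$, and $r:=\sqrt{\eta/\tau}\asymp\eta^{1/q}$;
\item[(R2)] the function $g(X)=\eta^{-1}(h(x+rX,y)-E)$ is within a sufficiently small absolute constant of $X^2/2$ in $C^6([-3,3])$;
\item[(R3)] $|(\Omega_1,\dots,\Omega_\ell)/\Omega_N-\beta|\lesssim\eta^{1/q}$.
\end{itemize}

\begin{proposition}\label{drift}
Under these assumptions there are $\rho,d>0$ with the following property. For each small $\eta$ there are $K\asymp\eta^{-1/(q(\ell+1))}$ and a trigonometric polynomial
\begin{equation}\label{f}
F=(1-\cos\phi)\operatorname{Re}\sum_{0<|k|\le K}(a_k+b_k\sin\phi)e^{ik\cdot\theta},\qquad |a_k|,|b_k|\le1,
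\end{equation}
such that, for $\exp(-\eta^{-2})\le\mu\le\eta^d$, the Hamiltonian
\[
H=h+\eta(\cos\phi-1)+\mu F
\]
has a solution whose actions stay in $U$ and move by at least $\rho$ in time at most $\mu^{-4}$.
\end{proposition}

In this section $P$ stands for a bound $C\eta^{-C}$, where $C$ may change from line to line but does not depend on $d$. Thus $\log(1/\mu)\le P$. The exponent $d$ is chosen last, so that $P\mu^{1/2}$ is small at each occurrence.

\paraga The next lemma supplies resonances that are crossed near the middle of the range of the separatrix.

\begin{lemma}\label{harm}
There is $K\asymp\eta^{-1/(q(\ell+1))}$ such that, at each point of the curve, one can find $k^0\in\Z^N$ and linearly independent $k^1,\dots,k^N\in\Z^N$ for which all the vectors
\[
k=k^0+\sum_{i=1}^Nm_ik^i,\qquad m_i\in\Z_{\ge0},\quad \sum m_i\le3,
\]
satisfy
\begin{equation}\label{active}
|k|\le K,\qquad k\cdot w\asymp K,\qquad |k\cdot\Omega+r\,k\cdot w|\le\tfrac1{10}\,r\,k\cdot w .
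\end{equation}
\end{lemma}

\begin{proof}
Let $K_0$ be a large constant times $\eta^{-1/(q(\ell+1))}$, and consider the convex body
\[
\mathcal C=\{k\in\R^N:\ |k|\le K_0,\ |k\cdot\Omega|\le rK_0\}.
\]
An integer point $p$ of the polar body can be written $p=t\Omega+e$ with $|t|\le(rK_0)^{-1}$ and $|e|\le K_0^{-1}$. If $p_N=0$, then $|t|\lesssim K_0^{-1}$, so $|p|<1$ and $p=0$. If $p_N\ne0$, then $|p_N|\lesssim(rK_0)^{-1}$, and (R3) gives $\operatorname{dist}(p_N\beta,\Z^\ell)\lesssim K_0^{-1}$. Hence $|p_N|\gtrsim K_0^\ell$ and $rK_0^{\ell+1}\lesssim1$, contrary to the choice of $K_0$.

So the polar body contains no non-zero integer point. By Mahler's transference theorem \cite[Ch.~VIII]{Cas59}, $N!\,\mathcal C$ contains independent integer vectors $k^1,\dots,k^N$.

Given a large constant $A$, choose $k^*\in\R^N$ with
\[
k^*\cdot w=AK_0,\qquad k^*\cdot\Omega=-ArK_0,\qquad |k^*|\lesssim AK_0 .
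\]
Obtain $k^0$ by rounding the coordinates of $k^*$ in the basis $(k^i)$. Each vector $k$ in the statement differs from $k^*$ by an element of $C\,\mathcal C$, with $C$ depending only on $N$. This gives \eqref{active} for $A$ large and $K$ a suitable multiple of $K_0$.
\end{proof}

\paraga Fix $\sigma$ and write $I(\sigma)=(x,y)$. The upper separatrix of $h+\eta(\cos\phi-1)$ is the graph $x_0(\phi)>x$, $0<\phi<2\pi$, defined by
\[
h(x_0(\phi),y)=E+\eta(1-\cos\phi).
\]
On it $\dot\phi=p_0(\phi):=\partial_xh(x_0(\phi),y)\asymp\lambda\sin(\phi/2)$, where $\lambda=\eta^{1-1/q}$. Set
\[
\Theta(\phi)=\int_\pi^\phi\frac{\Omega(x_0(\phi'),y)}{p_0(\phi')}\,d\phi',\qquad
\cL(\theta,\sigma)=\int_0^{2\pi}\frac{F(\phi,\theta+\Theta(\phi))}{p_0(\phi)}\,d\phi .
\]
Write $\cL=\cL_1+\cL_2$, where $\cL_1$ is the integral over $(0,\pi)$. Both $\Theta$ and $\partial_\sigma\Theta$ are bounded by $P(1+|\log\sin(\phi/2)|)$, and $|\partial_\sigma\log p_0|\le P$. Hence the $\theta$-derivatives of $\cL$ up to order $4$ are bounded by $P$ and are $P$-Lipschitz in $\sigma$. Below, $\nabla$ refers to $\theta$.

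\begin{lemma}\label{meln}
The coefficients in \eqref{f} can be chosen so that, for every $\sigma$, one has $\nabla^2\cL\le-1/P$ at each maximum point of $\cL(\cdot,\sigma)$.
\end{lemma}

\begin{proof}
We have $\cL=\operatorname{Re}\sum(a_kA_k+b_kB_k)e^{ik\cdot\theta}$, where
\[
(A_k,B_k)=\int_0^{2\pi}(1,\sin\phi)\,(1-\cos\phi)\,e^{ik\cdot\Theta(\phi)}\frac{d\phi}{p_0}.
\]
We first show that $|A_k|+|B_k|\ge1/P$ when $k$ satisfies \eqref{active}. Put $x_0=x+rX$ and use the rescaled time $t'=\eta t/r$. Then $d\phi/dt'=g'(X)$ and $g(X)=1-\cos\phi$. By (R2), $X(t')$ is close to $2/\cosh t'$, and $1-\cos\phi$ decays exponentially together with its derivative. The phase satisfies
\[
\frac{d}{dt'}\,k\cdot\Theta=\frac{k\cdot w}{\tau}\big(X-X_*+O(r)\big),\qquad X_*=-\frac{k\cdot\Omega}{r\,k\cdot w}\in\big[\tfrac9{10},\tfrac{11}{10}\big].
\]
Here $O(r)$ is a function of $X$ whose derivatives are also $O(r)$. The parameter $\nu=k\cdot w/\tau$ satisfies $K\lesssim\nu\le P$, so it tends to infinity.

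There are exactly two stationary points, both uniformly non-degenerate. They lie at angles $\phi_1,\phi_2$ near $\pi/3$ and $5\pi/3$. Away from them, an integration by parts gives a contribution $O(\nu^{-1})$. The stationary phase formula therefore yields, uniformly,
\[
\frac\eta r\,(A_k,B_k)=\nu^{-1/2}\big(z_1(1,\sin\phi_1)+z_2(1,\sin\phi_2)+o(1)\big),\qquad |z_1|,|z_2|\asymp1 .
\]
As $\sin\phi_1$ and $\sin\phi_2$ have opposite signs and are bounded away from zero, the lower bound follows.

Now choose all the $a_k,b_k$ independently and uniformly in the unit disc. For fixed $\theta,\sigma$ and a unit vector $\xi\in\R^N$, consider
\[
Z=\big(\nabla\cL,\ \nabla^2\cL\,\xi,\ \nabla^3\cL\,\xi^3\big)\in\R^{2N+1}.
\]
The harmonics of Lemma~\ref{harm} span the products of $e^{ik^0\cdot\theta}$ with the polynomials of degree at most $3$ in the $e^{ik^i\cdot\theta}$. Such products realize every $3$-jet at $\theta$. Since $|\det(k^i)|\ge1$, the coefficients needed are at most $P$ times the size of the jet.

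For each of these harmonics, retain a coefficient $a_k$ or $b_k$ whose factor $A_k$ or $B_k$ has modulus at least $1/P$, and condition on all the other coefficients. Then $Z$ is an affine function of a bounded number of the retained variables, and its linear part has a right inverse of norm at most $P$. Consequently
\[
\operatorname{Prob}(|Z|\le\delta)\le P\delta^{2N+1}.
\]

The triple $(\theta,\sigma,\xi)$ ranges over a compact manifold of dimension $2N$, on which $Z$ is $P$-Lipschitz. A net of mesh $\delta/P$ shows that $|Z|\le\delta/2$ occurs somewhere with probability at most $P\delta$. So for some choice of coefficients, $|Z|\ge1/P$ everywhere.

At a maximum point, let $-\gamma\le0$ be an eigenvalue of $\nabla^2\cL$ with unit eigenvector $\xi$. Maximality along the line directed by $\xi$, together with the bound on fourth derivatives, gives $|\nabla^3\cL\,\xi^3|\le P\sqrt\gamma$. Thus $|Z|\le\gamma+P\sqrt\gamma$, and $\gamma\ge1/P$.
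\end{proof}

\paraga We next describe one slow passage over the top of the pendulum.

\begin{lemma}\label{pass}
Let $\bar I=(\bar x,\bar y)$ satisfy
\[
|\bar I-I(\sigma)|\le\mu,\qquad \partial_xh(\bar I)=0,\qquad 0<e:=E-h(\bar I)\le\mu^4 .
\]
Consider the solution of energy $E$ through $\phi=0$, $\theta=\bar\theta$, $y=\bar y$, with $x>\bar x$. Along it, $\phi$ increases from $-\pi$ to $\pi$ in a time $t\asymp\lambda^{-1}\log(\eta/e)$. The values $\theta^\pm,y^\pm$ at $\phi=\pm\pi$, with angles lifted to $\R^N$, satisfy
\begin{align*}
\theta^+-\theta^-&=t\,\Omega(\bar I)+O(P),\\
y^+&=\bar y-\mu\nabla\cL_1(\theta^+,\sigma)+O(P\mu^2),\\
y^-&=\bar y+\mu\nabla\cL_2(\theta^-,\sigma)+O(P\mu^2).
\end{align*}
\end{lemma}

\begin{proof}
For $y$ within $1/P$ of $\bar y$, let $x_*(y)$ be the solution of $\partial_xh=0$ near $\bar x$. Put
\[
h_0(y)=h(x_*(y),y),\qquad \mathcal K=h(x,y)-h_0(y).
\]
On the branch $x>x_*(y)$ and for $\mathcal K\le3\eta$, the Morse lemma and (R2) give
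\[
p:=\partial_xh=\sqrt{\mathcal K}\,G_1(\sqrt{\mathcal K},y),\qquad x-x_*(y)=\sqrt{\mathcal K}\,G_2(\sqrt{\mathcal K},y),
\]
with $G_1\asymp\sqrt\tau$, $G_2\asymp1/\sqrt\tau$, and first derivatives bounded by $P$.

Since $\dot\phi=p$, we may use $\phi$ as the independent variable. Then $dy/d\phi=-\mu\nabla F/p$, and $|F|+|\nabla F|\le P\phi^2$. As long as $\mathcal K\ge\frac12(e+\eta(1-\cos\phi))$, we have $p\ge|\phi|/P$, and hence $|y-\bar y|\le P\mu\phi^2$. Conservation of energy then gives
\begin{equation}\label{kin}
\mathcal K=E-h_0(y)+\eta(1-\cos\phi)-\mu F=e+\eta(1-\cos\phi)(1+O(P\mu)).
\end{equation}
By continuity these estimates hold on all of $[-\pi,\pi]$. In particular $p\asymp\lambda(e/\eta+\phi^2)^{1/2}$, which gives the passage time. Furthermore
\[
|\dot\theta-\Omega(\bar I)|\le P(p+|y-\bar y|),\qquad \int p\,dt=2\pi,\qquad \int|y-\bar y|\,dt\le P\mu,
\]
and the first formula follows.

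For $\mu\le\phi\le\pi$, equation \eqref{kin} gives $p=p_0(1+O(P\mu))$. On this range the actions are within $P\mu$ of those on the separatrix at $I(\sigma)$. Integrating backwards from $\pi$, and using $\int_\mu^\pi d\phi/p_0\le P$, we find
\[
\theta(\phi)=\theta^++\Theta(\phi)+O(P\mu).
\]
Insert these estimates in $y^+-\bar y=-\mu\int_0^\pi\nabla F\,d\phi/p$. On $(0,\mu)$, both this integrand and that of $\nabla\cL_1$ are $O(P\phi)$. The formula for $y^+$ follows, and the one for $y^-$ is symmetric.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{drift}]
Take $0=\sigma_0<\dots<\sigma_J=1$ with steps comparable to $\mu^{3/2}$. Let $\vartheta_j^0\in[0,2\pi]^N$ be a maximum point of $\cL(\cdot,\sigma_j)$. By Lemma~\ref{meln}, $\nabla\cL(\cdot,\sigma_j)$ has a continuous local inverse $\Gamma_j$ on a ball of radius $1/P$ about $0$, with values within distance $1$ of $\vartheta_j^0$. Put $T=\mu^{-2}$, and choose $m_j\in2\pi\Z^N$ with $|m_j-T\Omega(I(\sigma_j))|\lesssim1$.

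We look for $J$ passages that join up. For $1\le j\le J$, the unknowns are $V_j,\bar\theta_j\in\R^N$ and $T_j\in\R$, with
\[
|V_j-m_j|\le P_0,\qquad T/C_1\le T_j\le C_1T,\qquad |\bar\theta_j|\le C_2T .
\]
For $0<j<J$ there is also an unknown $\vartheta_j$ with $|\vartheta_j-\vartheta_j^0|\le1$. We fix $\vartheta_0=\vartheta_0^0$ and $\vartheta_J=\vartheta_J^0$. The polynomial bound $P_0$ and the constants $C_1,C_2$ are specified below.

As the torsion is non-degenerate, $I\mapsto(h,\omega/|\omega|)$ is a local diffeomorphism. Let $\bar I_j$ be the point near $I(\sigma_j)$ at which $h=E-\eta\exp(-\lambda T_j)$ and $\omega$ is a positive multiple of $(0,V_j)$. Then $|\bar I_j-I(\sigma_j)|\le P\mu^2$. Lemma~\ref{pass}, applied to $(\bar I_j,\bar\theta_j)$, gives a passage of duration $t_j\asymp T_j$. Its endpoints $(\theta_j^\pm,y_j^\pm)$ depend continuously on the unknowns. Define
\begin{align*}
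R_j&=\theta_j^+-\theta_j^--t_j\Omega(\bar I_j),\\
W_j&=\mu^{-1}(y_j^+-y_{j+1}^-)+\nabla\cL_1(\theta_j^+,\sigma_j)+\nabla\cL_2(\theta_{j+1}^-,\sigma_j).
\end{align*}
The lemma gives $|R_j|\le P$, with a bound independent of $P_0$. Applied with $\sigma=\sigma_j$ to both adjacent passages, it also gives $|W_j|\le P\mu^{1/2}$.

Consider the continuous map
\begin{align*}
V_j&\mapsto m_j+\vartheta_j-\vartheta_{j-1}-R_j, &
T_j&\mapsto \frac{T_j\,|V_j|}{t_j\,|\Omega(\bar I_j)|},\\
\bar\theta_j&\mapsto\bar\theta_j-\theta_j^-+\vartheta_{j-1}, &
\vartheta_j&\mapsto\Gamma_j(W_j).
\end{align*}
We have $|V_j|\asymp T$ and $|\bar\theta_j-\theta_j^-|\lesssim t_j$. So, choosing $P_0$, $C_1$ and then $C_2$ large, the map sends the compact convex set of unknowns into itself. By Brouwer's theorem it has a fixed point.

At this fixed point $t_j\Omega(\bar I_j)=V_j$. Therefore $\theta_j^-=\vartheta_{j-1}$ and $\theta_j^+=\vartheta_j+m_j$. The equation $\nabla\cL(\vartheta_j,\sigma_j)=W_j$ now reads $y_j^+=y_{j+1}^-$. The values of $x$ also agree, because the two passages have the same energy and $H$ is increasing in $x$ on the upper branch.

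The passages thus form a single solution. Its actions follow the curve to within $O(\eta^{1/q})$, and its duration is $O(\mu^{-7/2})$.
\end{proof}

\paraga It remains to construct the curves.

\begin{proof}[Proof of Theorems~\ref{instab} and~\ref{main}]
Let $(I_*,v)$ be a regular contact of order $q$. By the implicit function theorem, every direction close to $v$ belongs to a nearby regular contact. So we may take $v$ rational. After a change of variables in $GL(n,\Z)$, we have $v=\partial_x$.

The vectors $\Omega$ and $w$ can be assumed independent at $I_*$. For $q\ge3$ this is automatic: otherwise $h''v=(0,w)$ would be parallel to $\omega$, and the torsion would be degenerate. For $q=2$, adding integer multiples of $v$ to the other basis vectors leaves $\Omega(I_*)$ unchanged and adds to $w$ any element of $\partial_x^2h\,\Z^N$. In that case we also arrange $\partial_x^2h>0$, by changing the sign of $H$, which only reverses time. We order the coordinates so that $\Omega_N\ne0$.

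Put $E=h(I_*)$. Near $I_*$, the equations $h=E$ and $\partial_x^jh=0$ for $1\le j<q$ define a manifold of dimension $n-q$. The direction of $\omega=(0,\Omega)$ is an immersion on this manifold. Hence $n-q$ of the ratios $\nu_i=\Omega_i/\Omega_N$, say the first ones, are coordinates on it. Consequently
\[
\Xi=(h,\partial_xh,\dots,\partial_x^{q-1}h,\nu_1,\dots,\nu_{n-q})
\]
is a local diffeomorphism at $I_*$.

Let $\ell=n-q-1$. Badly approximable vectors are dense, so we may choose $\beta$ close to $(\nu_1,\dots,\nu_\ell)(I_*)$. Let $\nu$ range over a short fixed interval about $\nu_{n-q}(I_*)$, and define the curve by
\[
\Xi=(E,0,\beta,\nu)\quad\text{if }q=2,\qquad
\Xi=(E,0,A\eta^{1-2/q},0,\dots,0,\beta,\nu)\quad\text{if }q\ge3 .
\]
Conditions (R1) and (R3) are immediate. For $q=2$ we have $g-X^2/2=O(r)$. For $q\ge3$ we have $r=A^{-1/2}\eta^{1/q}$, and Taylor's formula gives $g-X^2/2=O(r^q/\eta)=O(A^{-q/2})$ in $C^6$. So (R2) holds when the constant $A$ is large.

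In the original angles, $F$ has degree $O(K)$, so $|F|_s\le e^{CK}$. Apply Proposition~\ref{drift} with $\eta$ a small multiple of $\eps$, and with $\mu=e^{-C'K}$ for a large $C'$. The perturbation has norm at most $\eps$, and the drift time is at most $e^{4C'K}$, where $K\asymp\eps^{-1/(q(n-q))}$. This proves Theorem~\ref{instab}. Theorem~\ref{main} follows from Lemma~\ref{contact}.
\end{proof}

\begin{proof}[Proof of the second assertion of Theorem~\ref{stab}]
Let $\beta\in\R^{n-3}$ be small and badly approximable, and set
\[
h=I_n+\beta_1I_2+I_1I_2+(I_1-I_2)^q+\tfrac12(I_3^2+\dots+I_{n-1}^2).
\]
At the origin the torsion is $2v_1v_2+v_3^2+\dots+v_{n-1}^2$, which has $n-2$ positive eigenvalues. If its restriction to a subspace has a kernel $\R v$, then $v_1\ne v_2$, and $\varphi(u)=(v_1-v_2)^qu^q+O(u^{2q-2})$. So $(S_q)$ holds at the origin. By compactness of the Grassmannians, it holds on a small ball, whose radius does not depend on $\beta$.

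Take $x=I_1$ and $\xi=A\eta^{1/q}$. Consider the curve in $\{h=0\}$ on which
\[
I_1-I_2=\xi,\qquad I_2=-q\xi^{q-1},\qquad I_i=\beta_{i-1}\quad(3\le i\le n-2),
\]
and $I_{n-1}$ ranges over a short interval. There $\partial_xh=0$ and $\tau=q(q-1)\xi^{q-2}$. Also $g-X^2/2=O(r/\xi)=O(A^{-q/2})$. Finally $\omega_n=1$ and $(\omega_2,\dots,\omega_{n-2})=\beta+O(\xi)$. Proposition~\ref{drift} therefore applies with $\ell=n-3$, and we conclude as in the previous proof.
\end{proof}

\section{Stability in the analytic case}

We argue by induction on the dimension of the space spanned by the resonances that a solution meets. In the usual scheme, each step takes a root of the previous bound, which is the origin of the product of indices. We avoid this by carrying through the induction a curve along which $h$ is almost constant. At each step this curve is either prolonged or replaced, and its length grows only by an arithmetic factor.

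\paraga We use the following form of the Normal Form Lemma of \cite{Pos93}. Here $\|\cdot\|_{r,\sigma}$ is the exponentially weighted Fourier norm on the complex $(r,\sigma)$-neighbourhood of $\T^n\times D$, where $r$ is the width in the actions and $\sigma$ the width in the angles.

\begin{theorem}[P\"oschel]\label{nf}
Let $M$ be a rational subspace. Let $D$ be a set of actions on which $|k\cdot\omega|\ge\delta$ for all $k\in\Z^n\setminus M$ with $|k|_1\le K$. Suppose that
\[
\|g\|_{r,\sigma}\le\eps,\qquad K\sigma\ge6,\qquad Kr\le c\delta,\qquad K\eps\le c\delta r,
\]
where $c>0$ depends only on $h$. Then there is a real-analytic symplectic embedding $\Psi$ of the $(r/2,\sigma/6)$-neighbourhood into the $(r,\sigma)$-neighbourhood, moving the actions by $O(K\eps/\delta)$, such that
\[
(h+g)\circ\Psi=h+g'+g'' .
\]
The harmonics of $g'$ lie in $M$, and on the smaller neighbourhood $\|g'\|\lesssim\eps$ and $\|g''\|\le e^{-K\sigma/6}\eps$.
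\end{theorem}

The map $\Psi$ is a composition of Hamiltonian flows. Their generators are obtained from $g$ by Fourier truncations, divisions by $k\cdot\omega$, and Poisson brackets. So if the harmonics of $g$ lie in a subspace $M_0$, then $\Psi$ preserves $\pi_{M_0^\perp}I$.

Fix a solution of energy $E$ on an interval $[0,T]$ with $T\le e^{cK}$, where $c$ is small and $K$ is large. Put $\delta=C_0^2K\sqrt\eps$ with $C_0$ a large constant. A vector $k\in\Z^n$ with $|k|_1\le K$ is \emph{active} at time $t$ if $|k\cdot\omega(I(t))|\le\delta$. The \emph{span} of a compact interval $J\subset[0,T]$ is the subspace generated by the vectors active at some time of $J$.

A \emph{shadow} of an interval $J$ of span $M$ is a continuous path $\hat I:J\to\Pi$, where $\Pi$ is an affine subspace directed by $M$, such that
\[
|\hat I(t)-I(t)|\lesssim\sqrt\eps,\qquad |h(\hat I(t))-E|\lesssim\eps .
\]

\begin{lemma}\label{shadow}
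Let $J_1\supset J_2\supset\dots$ be intervals with strictly decreasing spans $M_1\supsetneq M_2\supsetneq\dots$. They have shadows in nested affine subspaces $\Pi_1\supset\Pi_2\supset\dots$. The shadow of $J_i$ depends only on $J_1,\dots,J_i$, and the constants are uniform.
\end{lemma}

\begin{proof}
Start with $g_0=f$, $M_0=\R^n$ and $r=C_0\sqrt\eps$. At step $i$, apply Theorem~\ref{nf} to $h+g_{i-1}$, with $D=I(J_i)$ and $M=M_i$. Call $g_i$ the resulting resonant term. There are at most $n+1$ steps, so the hypotheses hold at each step if $C_0$ is large.

Each transformation moves the actions by much less than the final width $2^{-n-1}r$. Hence the solution stays in the image of the successive transformations. After step $i$ the full Hamiltonian is $h+g_i$, up to a remainder $O(\eps e^{-c'K})$. Thus the new actions $I^{(i)}$ satisfy $h(I^{(i)})=E+O(\eps)$, and $\pi_{M_i^\perp}I^{(i)}$ varies by $O(\eps)$ on $J_i$.

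Moreover $\pi_{M_{i-1}^\perp}I^{(i)}=\pi_{M_{i-1}^\perp}I^{(i-1)}$. So we can choose $\Pi_i\subset\Pi_{i-1}$ within $O(\eps)$ of $I^{(i)}(J_i)$. The shadow is the projection of $I^{(i)}$ onto $\Pi_i$.
\end{proof}

\paraga We now record the local consequences of $(S_q)$. By compactness it suffices to work in a small ball $U$, and we suppose for the moment that $I([0,T])\subset U$.

After a change of the sign of $H$, the torsion at the centre of $U$ is positive on a hyperplane $V$ of $\omega^\perp$. Let $u$ be a unit linear form vanishing on $V\oplus\R\omega$. There is $c_0>0$ such that, on a neighbourhood of $U$ much larger than $U$,
\[
h''v^2\ge c_0|v|^2\qquad\text{whenever}\quad |u(v)|\le c_0|v|,\quad|\omega\cdot v|\le c_0|v| .
\]

Let $\Pi$ be an affine subspace directed by $M$, containing a point of $U$ where $|\pi_M\omega|$ is small. If $|u|\le c_0$ on the unit sphere of $M$, then $h$ is uniformly convex on $\Pi$ near $U$, and we call $\Pi$ \emph{convex}.

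Otherwise put $Y=M\cap\ker u$. Then $h$ is uniformly convex on the slices of $\Pi$ on which $u$ is constant. Its minimum points on these slices form a curve $\gamma_\Pi(u)$, the \emph{valley} of $\Pi$. The valley is defined on a fixed neighbourhood of the interval $u(U)$ and has uniformly bounded derivatives. With $\varphi=h\circ\gamma_\Pi$, the points $I\in\Pi$ near $U$ satisfy
\begin{equation}\label{valley}
|I-\gamma_\Pi(u(I))|\asymp|\pi_Y\omega(I)|,\qquad h(I)-\varphi(u(I))\asymp|\pi_Y\omega(I)|^2 .
\end{equation}

By $(S_q)$ and compactness, $\max_{2\le i\le q}|\varphi^{(i)}|\gtrsim1$ on $u(U)$, if $U$ is small enough. Taylor's formula then gives, for intervals $\Delta\subset u(U)$,
\begin{equation}\label{type}
|\Delta|^q\lesssim\osc_\Delta\varphi .
\end{equation}

\paraga For a span $M$, let $|M|$ be the covolume of $M\cap\Z^n$ in $M$, with $|\{0\}|=1$. Set
\[
D_M=\eps^{1/q}\,\frac{(AK)^{\dim M}}{|M|},
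\]
where $A$ is a large constant. \emph{No implicit constant below depends on $A$.} We choose $K$ so that $\eps^{1/q}(AK)^n$ is a sufficiently small constant. Thus $K\asymp\eps^{-1/(qn)}$ once $A$ is fixed, and all the $D_M$ are small.

Suppose that $M=M'+\R k$ with $|k|\le K$, and that $k$ lies at distance $d>0$ from $M'$. Then $|M|\le d\,|M'|\le K|M'|$. Splitting $k$ along $M'$ and its orthogonal complement gives
\begin{equation}\label{vol}
|M|\,|\pi_M\omega|\le|M'|\,\big(2K|\pi_{M'}\omega|+|k\cdot\omega|\big).
\end{equation}
In particular $D_M\ge\eps^{1/q}$, and $D_M\ge AD_{M'}$ for spans $M'\subsetneq M$.

The next statement is the heart of the proof.

\begin{lemma}\label{ind}
Let $J$ have span $M$, let $\hat I:J\to\Pi$ be a shadow given by Lemma~\ref{shadow}, and put $D=D_M$. Then $M\ne\R^n$, and one of the following holds.
\begin{itemize}
\item[(a)] The diameter of $\hat I(J)$ and $\max_J|\pi_M\omega(\hat I)|$ are $\lesssim D^{q/2}$.
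\item[(b)] There are a valley $\gamma$ of an affine subspace of $\Pi$, and an interval $\Delta\supset u(\hat I(J))$ of length $\lesssim D$, such that $|h\circ\gamma-E|\lesssim D^q$ on $\Delta$ and, on $J$,
\[
|\hat I-\gamma(u(\hat I))|+|\pi_M\omega(\hat I)|\lesssim D^{q/2}+\osc_\Delta(\pi_M\omega\circ\gamma).
\]
\end{itemize}
In both cases the diameter of $I(J)$ is $\lesssim D$.
\end{lemma}

\begin{proof}
The last assertion follows from (a) or (b), because $q\ge2$ and $\sqrt\eps\le D^{q/2}$. We prove the alternative by induction on $\dim M$. For $M=\{0\}$ the shadow is constant, so (a) holds. Let $M\ne\{0\}$, and let
\[
\rho=\max_J|\pi_M\omega(\hat I)|
\]
be attained at $t_0$.

\medskip\noindent\emph{Step 1: a subinterval.} If $\{t_0\}$ has span $M$, repeated use of \eqref{vol} gives $\rho\lesssim A^{-1}(D/\eps^{1/q})\sqrt\eps$. Hence $\rho\le D^{q/2}$, and we go to Step 4.

Otherwise, enlarge $\{t_0\}$ continuously to $J$, moving one endpoint at a time, and stop just before the span becomes $M$. We obtain an interval $J'\ni t_0$ of span $M'\subsetneq M$, with an endpoint $t_1$. The space $M$ is generated by $M'$ and by vectors with $|k|_1\le K$ and $|k\cdot\omega(I(t_1))|\le2\delta$.

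Give $J'$ a shadow in a subspace of $\Pi$. Put $D'=D_{M'}$ and $G=D/D'\ge A$. Repeated use of \eqref{vol} gives, at time $t_1$,
\begin{equation}\label{node}
|\pi_M\omega|\lesssim A^{-1}G\,\big(|\pi_{M'}\omega|+\sqrt\eps\big).
\end{equation}
This holds on the solution and on both shadows, as they differ by $O(\sqrt\eps)$.

If $J'$ satisfies (a), then $\rho\lesssim A^{-1}GD'^{\,q/2}\le A^{-1}D^{q/2}$. Again $\rho\le D^{q/2}$, and we go to Step 4.

\medskip\noindent\emph{Step 2: prolonging the curve.} Suppose that $J'$ satisfies (b), with a curve $\gamma$ and an interval $\Delta'$. Put $\psi=\pi_M\omega\circ\gamma$ and $z'=\osc_{\Delta'}\psi$. Since $M'\subset M$, the oscillation occurring in (b) for $J'$ is at most $z'$. Then \eqref{node} and (b) give
\begin{equation}\label{rho1}
\rho+\max_{\Delta'}|\psi|\lesssim A^{-1}G\,\big(D'^{\,q/2}+z'\big).
\end{equation}

Attach intervals $\Delta^-$ and $\Delta^+$, each of length $G|\Delta'|$, to the left and right of $\Delta'$. Call the union $\Delta$, so that $|\Delta|\lesssim D$, and put $z=\osc_\Delta\psi$.

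Compare $h\circ\gamma$ and $\psi$ with their Taylor polynomials of degree $q-1$ at the centre of $\Delta'$. The errors are $O(D'^{\,q})$ on $\Delta'$ and $O(D^q)$ on $\Delta$. For polynomials of this degree, passing from $\Delta'$ to $\Delta$ multiplies the supremum by at most $CG^{q-1}$, and multiplies the oscillation by at least $cG$. Moreover, their oscillations on $\Delta^-$, $\Delta^+$ and $\Delta$ are comparable. Therefore
\begin{equation}\label{taylor}
\max_\Delta|h\circ\gamma-E|\lesssim D^q,\qquad Gz'\lesssim z+D^q,\qquad z\lesssim\osc_{\Delta^\pm}\psi+D^q .
\end{equation}
Inserting the second inequality in \eqref{rho1} yields
\begin{equation}\label{rho2}
\rho+\max_{\Delta'}|\psi|\lesssim A^{-1}\big(D^{q/2}+z\big).
\end{equation}

Since $z\lesssim D$, the number $\rho$ is small. The same was true in the two cases settled in Step 1. As $\omega$ is bounded away from zero, $M\ne\R^n$, and the description of $\Pi$ in the second paragraph of this section applies.

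Let $C_3$ be a large constant, chosen before $A$. If $z\le C_3D^{q/2}$, then \eqref{rho2} gives $\rho\le D^{q/2}$, and we go to Step 4.

\medskip\noindent\emph{Step 3: the case $z>C_3D^{q/2}$.} The subspace $\Pi$ is not convex, because it contains a subspace with a valley. We have $|\Delta|\gtrsim z\ge D^{q/2}$. The first bound in \eqref{taylor} and Markov's inequality for the Taylor polynomial give, on $\Delta$,
\[
|\omega(\gamma)\cdot\gamma'|=|(h\circ\gamma)'|\lesssim D^q/|\Delta|\lesssim D^{q/2}.
\]
Now $\gamma'$ is a bounded vector of $M$ with $u(\gamma')=1$. Hence
\[
|\psi|\lesssim|\pi_Y\omega(\gamma)|+D^{q/2}\qquad\text{on }\Delta .
\]

By \eqref{taylor}, there are points $u_\pm\in\Delta^\pm$ with $|\psi(u_\pm)|\gtrsim z$. For $C_3$ large it follows that $|\pi_Y\omega(\gamma(u_\pm))|\gtrsim z$. Then \eqref{valley} and \eqref{taylor} give
\[
\varphi(u_\pm)\le E-cz^2 .
\]
On the shadow, however, \eqref{valley} gives $\varphi(u(\hat I))\ge E-C(\eps+\rho^2)$. Here $\eps\le z^2/C_3^2$, and $\rho\lesssim z/A$ by \eqref{rho2}. So $u(\hat I)$ never takes the values $u_\pm$.

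By \eqref{rho2}, $|\psi|\lesssim z/A$ on $\Delta'$. As $\psi$ is Lipschitz, the points $u_\pm$ lie at distance $\gtrsim z\ge C_3\sqrt\eps$ from $\Delta'$. But $u(\hat I(t_0))$ is within $O(\sqrt\eps)$ of $\Delta'$. Therefore
\[
u(\hat I(J))\subset(u_-,u_+)\subset\Delta .
\]
Finally, $|\psi|\lesssim z$ on $\Delta$. By \eqref{valley}, both $\hat I$ and $\gamma(u(\hat I))$ lie within $O(z)$ of $\gamma_\Pi(u(\hat I))$. Thus (b) holds with the same curve $\gamma$ and the interval $\Delta$.

\medskip\noindent\emph{Step 4: the case $\rho\le D^{q/2}$.} If $\Pi$ is convex, the diameter of $\hat I(J)$ is $\lesssim\rho$, and (a) holds. Otherwise take $\gamma=\gamma_\Pi$ and $\Delta=u(\hat I(J))$. By \eqref{valley},
\[
|\hat I-\gamma(u(\hat I))|\lesssim D^{q/2}\ \text{ on }J,\qquad |\varphi-E|\lesssim D^q\ \text{ on }\Delta .
\]
By \eqref{type}, $|\Delta|\lesssim D$. So (b) holds.

In every case the new constants depend only on those for lower dimensions, and not on $A$. One large value of $A$ therefore serves for all the steps of the induction.
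\end{proof}

\paraga We can now conclude.

\begin{proof}[Proof of the first assertion of Theorem~\ref{stab}]
Cover $\overline B$ by finitely many balls whose concentric doubles can serve as $U$, and choose one containing $I_0$. Let $T$ be the smaller of $e^{cK}$ and the first time at which the actions reach the boundary of a slightly smaller ball than $U$.

By Lemma~\ref{ind}, the span $M$ of $[0,T]$ is a proper subspace, and for $0\le t\le T$,
\[
|I(t)-I_0|\lesssim D_M\le\eps^{1/q}(AK)^{n-1}\lesssim K^{-1}.
\]
For small $\eps$ the actions cannot reach that boundary, so $T=e^{cK}$. Since $K\asymp\eps^{-1/(qn)}$, this is the required estimate. Negative times are treated in the same way.
\end{proof}

\section{The Gevrey case}

Lemma~\ref{contact}, Proposition~\ref{drift} and the construction of the curves apply to any smooth $h$. Only the estimate of the norm of the perturbation changes.

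\begin{proof}[Proof of Theorem~\ref{gevrey}]
Since $\sum_l x_l^\alpha\le(\sum_l x_l)^\alpha$ for non-negative $x_l$, we have, for $k\in\Z^n$,
\[
|e^{ik\cdot\theta}|_{\alpha,L}=\prod_{i=1}^n\sum_{l\ge0}\bigg(\frac{(L|k_i|^{1/\alpha})^l}{l!}\bigg)^{\alpha}\le\exp\Big(\alpha L\sum_{i=1}^n|k_i|^{1/\alpha}\Big).
\]
Hence $|F|_{\alpha,L}\le\exp(CK^{1/\alpha})$. Take $\eta$ to be a small multiple of $\eps$, and $\mu=\exp(-C'K^{1/\alpha})$ with $C'$ large. For small $\eps$ this value of $\mu$ lies in the range allowed by Proposition~\ref{drift}, and the perturbation has Gevrey norm at most $\eps$.

A regular contact of order $q\le n-1$ thus produces a drift of fixed size in time at most $\exp\big(C\eps^{-1/(\alpha q(n-q))}\big)$. Lemma~\ref{contact} provides such a contact with $q=2$ in general, and with $q=3$ when the torsion is somewhere indefinite.
\end{proof}

\begin{thebibliography}{CLSV85}
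\bibitem[Arn64]{Arn64} V.~I. Arnold, \emph{Instability of dynamical systems with several degrees of freedom}, Sov. Math. Dokl. 5 (1964).
\bibitem[Bar25]{Bar25} S.~Barbieri, \emph{Semi-algebraic geometry and generic Hamiltonian stability}, Adv. Math. 482 (2025), 110643.
\bibitem[BFG98]{BFG98} G.~Benettin, F.~Fass\`o, M.~Guzzo, \emph{Nekhoroshev-stability of $L_4$ and $L_5$ in the spatial restricted three-body problem}, Regul. Chaotic Dyn. 3 (1998).
\bibitem[Bes96]{Bes96} U.~Bessi, \emph{An approach to Arnold's diffusion through the calculus of variations}, Nonlinear Anal. 26 (1996).
\bibitem[Bes97]{Bes97} U.~Bessi, \emph{Arnold's example with three rotators}, Nonlinearity 10 (1997).
\bibitem[BM11]{BM11} A.~Bounemoura, J.-P. Marco, \emph{Improved exponential stability for near-integrable quasi-convex Hamiltonians}, Nonlinearity 24 (2011).
\bibitem[Cas59]{Cas59} J.~W.~S. Cassels, \emph{An introduction to the geometry of numbers}, Springer, 1959.
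\bibitem[CY04]{CY04} C.-Q. Cheng, J.~Yan, \emph{Existence of diffusion orbits in a priori unstable Hamiltonian systems}, J. Differential Geom. 67 (2004).
\bibitem[CFG19]{CFG19} L.~Chierchia, M.~A. Faraggiana, M.~Guzzo, \emph{On steepness of 3-jet non-degenerate functions}, Ann. Mat. Pura Appl. 198 (2019).
\bibitem[CLSV85]{CLSV85} B.~V. Chirikov, M.~A. Lieberman, D.~L. Shepelyansky, F.~M. Vivaldi, \emph{A theory of modulational diffusion}, Physica D 14 (1985).
\bibitem[GCB16]{GCB16} M.~Guzzo, L.~Chierchia, G.~Benettin, \emph{The steep Nekhoroshev's theorem}, Comm. Math. Phys. 342 (2016), 569--601.
\bibitem[GLF11]{GLF11} M.~Guzzo, E.~Lega, C.~Froeschl\'e, \emph{First numerical investigation of a conjecture by N.~N.~Nekhoroshev about stability in quasi-integrable systems}, Chaos 21 (2011).
\bibitem[Loc92]{Loc92} P.~Lochak, \emph{Canonical perturbation theory via simultaneous approximation}, Russian Math. Surveys 47 (1992).
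\bibitem[LN92]{LN92} P.~Lochak, A.~I. Neishtadt, \emph{Estimates of stability time for nearly integrable systems with a quasiconvex Hamiltonian}, Chaos 2 (1992).
\bibitem[MS02]{MS02} J.-P. Marco, D.~Sauzin, \emph{Stability and instability for Gevrey quasi-convex near-integrable Hamiltonian systems}, Publ. Math. IH\'ES 96 (2002).
\bibitem[Nek73]{Nek73} N.~N. Nekhoroshev, \emph{Stable lower estimates for smooth mappings and for the gradients of smooth functions}, Math. USSR Sbornik 19 (1973).
\bibitem[Nek77]{Nek77} N.~N. Nekhoroshev, \emph{An exponential estimate of the time of stability of nearly integrable Hamiltonian systems}, Russian Math. Surveys 32 (1977).
\bibitem[P\"os93]{Pos93} J.~P\"oschel, \emph{Nekhoroshev estimates for quasi-convex Hamiltonian systems}, Math. Z. 213 (1993).
\bibitem[Zha11]{Zha11} K.~Zhang, \emph{Speed of Arnold diffusion for analytic Hamiltonian systems}, Invent. Math. 186 (2011), 255--290.
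\bibitem[ZZ17]{ZZ17} J.~Zhang, K.~Zhang, \emph{Improved stability for analytic quasi-convex nearly integrable systems and optimal speed of Arnold diffusion}, Nonlinearity 30 (2017), 2918--2929.
\end{thebibliography}

\end{document}
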